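\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{teor}{Theorem}[section]
\newtheorem{propo}[teor]{Proposition}
\newtheorem{lemma}[teor]{Lemma}
\newtheorem{cor}[teor]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teor]{Definition}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\pd}{\partial}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\D}{\mathsf D}
\newcommand{\G}{\mathsf G}
\newcommand{\PP}{\mathsf P}
\newcommand{\lsim}{\lesssim}
\newcommand{\step}[1]{\begin{center}\textbf{#1}\end{center}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

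\title{Anomalous Dissipation for Continuous Leray Solutions of the Hypodissipative Navier-Stokes Equations up to the Sharp Exponent $1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the unforced Navier-Stokes equations with dissipation $(-\Delta)^\theta$ on $\T^d$, $d\geq2$. For every $\theta<1/2$ we construct H\"older continuous Leray solutions whose total energy, kinetic plus dissipated, decreases strictly on an interval of time. The data which generate a continuum of such solutions are dense in $L^2$. The range is sharp, because bounded Leray solutions satisfy the energy equality when $\theta\geq1/2$. Results of this kind were known for $\theta<1/3$ (\cite{CDD,DR,G}).
\end{abstract}
\textbf{Keywords}: Convex integration, hypodissipative Navier-Stokes equations, energy equality, intermittency, wild initial data

\section{Introduction}

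Onsager's conjecture, now a theorem, identifies $1/3$ as the H\"older exponent which separates conservative solutions of the Euler equations from possibly dissipative ones. Conservation above this exponent was proved in \cite{CET}. Below it, counterexamples were built in \cite{I,BDSV} by convex integration, a method brought to fluid dynamics by De Lellis and Sz\'ekelyhidi \cite{DLS}. The data which generate infinitely many such admissible solutions are dense in $L^2$ by \cite{DS,DRS}.

The viscous counterpart of this question concerns the equations
\begin{equation}\label{FNS}
\begin{cases}
\pd_tv+\dv(v\otimes v)+\nabla p+(-\Delta)^\theta v=0\\
\dv v=0
\end{cases}
\end{equation}
on $\T^d=\R^d/\Z^d$, and their total energy
\[
\mathfrak E_v(t):=\frac12\|v(t)\|_{L^2}^2+\int_0^t\|(-\Delta)^{\theta/2}v(\tau)\|_{L^2}^2\,d\tau .
\]
A \emph{Leray solution} is a weak solution $v\in L^\infty([0,\infty);L^2)\cap L^2_{loc}([0,\infty);H^\theta)$, weakly continuous in time, such that
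\begin{equation}\label{EI}
\mathfrak E_v(t)\leq\mathfrak E_v(t_0)\qquad\text{for $t_0=0$ and a.e. $t_0>0$, and for all }t>t_0.
\end{equation}
Since Leray's paper \cite{L} it has been asked whether such solutions are unique and whether \eqref{EI} can be strict. A strict inequality is called \emph{anomalous dissipation}: energy is lost by a mechanism other than viscosity.

For $\theta=1$, non-uniqueness has been obtained with a force in \cite{ABC}, and without one in the preprints \cite{HWY,HQSZ}. These solutions are smooth for positive times, and so have no anomalous dissipation. The convex integration solutions of \cite{BV,BCV,CL} do violate the energy balance, but they are not Leray solutions.

Unforced Leray solutions with anomalous dissipation were first found by Colombo, De Lellis and De Rosa \cite{CDD}. They built H\"older continuous weak solutions on $\T^3$ for all $\theta<1/2$, and could prove \eqref{EI} for $\theta<1/5$. De Rosa \cite{DR} reached $\theta<1/3$, and Gorini \cite{G} proved the $L^2$-density of the corresponding data in that range. All three papers bound the dissipation by the embedding $C^\beta\subset H^\theta$, $\beta>\theta$, which Onsager's theorem confines to $\theta<1/3$. To our knowledge, no unforced Leray solution with anomalous dissipation has been known for any $\theta\geq1/3$.

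For the Euler equations on $\T^3$, the intermittent schemes of \cite{BMNV,NV} give non-conservative solutions in $C^0_tH^s_x$ for all $s<1/2$. These solutions are not known to be bounded, and the schemes are inviscid. Our main results are the following.

\begin{teor}[Continuous Leray solutions with anomalous dissipation]\label{main}
Let $d\geq2$ and $0<\theta<s<1/2$. There exists $\beta>0$ with the following property. For every smooth divergence-free field $w$ and every $\delta>0$ there are a time $T>0$, a datum $w_\delta$ with
\[
\|w_\delta-w\|_{C^\beta}+\|w_\delta-w\|_{H^s}<\delta,
\]
and a continuum of Leray solutions of \eqref{FNS} with datum $w_\delta$, pairwise distinct on $[0,T]$, which satisfy
\begin{gather}
v\in C^\beta(\T^d\times[0,T])\cap C^0([0,T];H^s(\T^d)),\label{reg}\\
\mathfrak E_v\in C^1([0,T]),\qquad\mathfrak E_v'\leq-1\quad\text{on }[0,T].\label{anom}
\end{gather}
\end{teor}

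The time $T$ above is short. If the datum is not constrained, any time interval is allowed.

\begin{teor}[Energy profiles and long times]\label{long}
Let $d,\theta,s,\beta$ be as above, and let $T>0$.
\begin{enumerate}
\item[(a)] For every smooth $e:[0,T]\to(0,\infty)$ there is a weak solution of \eqref{FNS} which satisfies \eqref{reg} and $\|v(t)\|_{L^2}^2=e(t)$ on $[0,T]$.
\item[(b)] There is a Leray solution which satisfies \eqref{reg} and \eqref{anom}.
\end{enumerate}
\end{teor}

In the other direction we have the following known fact (cf.\ \cite{CET,CCFS}), whose short proof is recalled in Appendix \ref{app}.

\begin{propo}[Energy equality]\label{rigid}
Let $v$ be a Leray solution. Assume that $\theta\geq1/2$ and $v$ is bounded on $\T^d\times[0,T]$, or that $\theta<1/2$ and $v\in L^\infty([0,T];C^\beta)$ with $\beta>1-2\theta$. Then $\mathfrak E_v$ is constant on $[0,T]$.
\end{propo}

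\begin{cor}[The sharp exponent]
Let $d\geq2$ and $\theta>0$. Leray solutions of \eqref{FNS} which are bounded on some interval $[0,T]$ and violate the energy equality there exist if and only if $\theta<1/2$. The same is true with ``H\"older continuous'' in place of ``bounded''.
\end{cor}

Theorem \ref{main} also extends to all $\theta<1/2$, with a smaller H\"older exponent, the density of wild data for H\"older solutions proved in \cite{G}. Its solutions are not smooth on any subinterval of $[0,T]$, so they have no epochs of regularity there. The proof applies without viscosity as well, and gives dissipative Euler flows in the class \eqref{reg} for all $d\geq2$ and $s<1/2$.

Our exponent $\beta$ is small, and we do not reach the bound $1-2\theta$. We do not claim the local energy inequality. Unbounded solutions with $\theta\geq1/2$, and in particular the case $\theta=1$, are not covered.

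The proof is a convex integration scheme in which each step solves the equations, to an arbitrarily high order, outside a thin neighbourhood of a family of moving hyperplanes. It uses several ideas from the literature. Errors are concentrated in time in \cite{BCV,CL}, and on boundary layers of laminates in \cite{RZZ}. Directions of oscillation are separated by temporal correctors in \cite{CL,GR}. The iterative correction of amplitudes is due to K\"all\'en \cite{K}. Pointwise bounds on the stress and local anti-divergences with negligible remainders appear in \cite{BMNV,GKN}. Our waves are large-amplitude expansions in the spirit of \cite{CGM}, written in the impulse variable of \cite{O}. No result of these papers is needed below.

Section \ref{prel} collects some tools, and Section \ref{sub} defines the approximate solutions. Section \ref{strat} explains the scheme and fixes its parameters. Section \ref{props} states two propositions, from which the theorems are deduced in Section \ref{fin}. Sections \ref{prof}--\ref{iter} prove the two propositions.

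\section{Preliminaries}\label{prel}

We write $X=(x,t)$, and $\pd^\gamma$ denotes a derivative in space and time. We set $\|f\|_{H^s}:=\|(1-\Delta)^{s/2}f\|_{L^2}$ and $I:=d(d+1)/2$. The traceless part of a matrix $S$ is $S^\circ$.

We use two classical facts about \eqref{FNS}. A smooth divergence-free datum has a smooth solution for a short time. Every divergence-free $L^2$ datum has a Leray solution. See \cite{CDD,DR}; the standard proofs work in every dimension.

\begin{lemma}[Geometric lemma]\label{geo}
There are $c_0>0$, vectors $\xi_i\in\R^d$ and $\eta_i\in\Z^d\setminus\{0\}$ with $\xi_i\cdot\eta_i=0$, and linear functionals $L_i$, $1\leq i\leq I$, such that every symmetric matrix $B$ equals $\sum_iL_i(B)\xi_i\otimes\xi_i$, and $L_i(B)>0$ if $|B-\Id|\leq3c_0$.
\end{lemma}
\begin{proof}
If the $\xi_i$ are the edges of a regular simplex, the matrices $\xi_i\otimes\xi_i$ form a basis of the symmetric matrices, and their sum is a positive multiple of $\Id$. After a small perturbation the $\xi_i$ are rational, and $\Id$ still has positive coordinates. A rational vector is orthogonal to a nonzero integer vector.
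\end{proof}

For a periodic vector field $f$ with zero mean we set
\begin{equation}\label{antidiv}
\mathcal Rf:=\big(\nabla\Delta^{-1}f+(\nabla\Delta^{-1}f)^T\big)^\circ .
\end{equation}
Then $\dv\mathcal Rf-f$ is a gradient.

\begin{lemma}[Mollification]\label{moll}
Let $M\geq1$. Fix a kernel in $C_c^\infty(B_1)$, $B_1\subset\R^{d+1}$, with integral $1$ and vanishing moments of orders $1,\dots,M$. Let $0<\e<1$, $\mu=\lambda/\e$, and let $f^\sharp$ be the space-time mollification of $f$ at scale $1/\mu$. Suppose that $\omega>0$, that $|\pd^\gamma\omega|\leq\lambda\omega$ for $|\gamma|=1$, and that $|\pd^\gamma f|\leq\lambda^{|\gamma|}\omega$ for $|\gamma|\leq M$. Then
\[
|\pd^\gamma f^\sharp|\leq C_\gamma\mu^{|\gamma|}\omega\quad\text{for all }\gamma,\qquad
|\pd^\gamma(f-f^\sharp)|\leq C\e^M\mu^{|\gamma|}\omega\quad\text{for }|\gamma|\leq M.
\]
\end{lemma}
\begin{proof}
The weight $\omega$ varies by a bounded factor on balls of radius $1/\mu$. For the first bound, differentiate the kernel. For the second, apply Taylor's formula to $\pd^\gamma f$ with a remainder of order $M-|\gamma|$.
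\end{proof}

Given $N\geq1$ and $0<\ell<1$, we will use the $1$-periodic function
\[
P_\ell(\sigma):=(1+\ell^{-2}\sin^2\pi\sigma)^{-N}.
\]
A direct computation shows that, with constants independent of $\ell$,
\begin{equation}\label{bump}
|P_\ell^{(k)}|\lsim\ell^{-k}P_\ell,\qquad
\int_0^1P_\ell^{\,p}\sim\ell\ \text{ if }\tfrac1N\leq p\leq1,\qquad
P_\ell(\sigma)\gtrsim1\ \text{ if }\dist(\sigma,\Z)\leq2\ell .
\end{equation}

\section{Approximate solutions}\label{sub}

We work on $\T^d\times\R$ with a slightly more general equation. Let $\bar v$ be a smooth divergence-free field, and let $\nu_1,\nu_2$ be smooth functions of time. We assume that, for a fixed sequence of constants $\bar C_k$,
\begin{equation}\label{data}
\|\bar v\|_{C^k},\ \|\nu_1\|_{C^k},\ \|\nu_2\|_{C^k}\leq\bar C_k\qquad\text{for all }k.
\end{equation}
We set
\begin{equation}\label{Lam}
\Lambda:=\nu_1(t)(-\Delta)^\theta+\nu_2(t),\qquad\cE(v):=\pd_tv+\dv(v\otimes v)+\Lambda v,
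\end{equation}
and look for solutions of
\begin{equation}\label{gen}
\cE(v)+\nabla p=\cE(\bar v),\qquad\dv v=0.
\end{equation}
The integer $M$ below is fixed in the next section.

\begin{defi}[Weighted subsolutions]
A \emph{weighted subsolution with frequency $\lambda$ and amplitude $\e$} is a smooth triple $(v,R,\varrho)$, with $\dv v=0$, $R$ symmetric and traceless, and $0<\varrho\leq1$, such that
\[
\cE(v)+\nabla p=\cE(\bar v)+\dv R
\]
for some $p$, and such that, for $|\gamma|\leq M$,
\begin{equation}\label{ind}
|\pd^\gamma v|\leq\lambda^{|\gamma|}\ \ (\gamma\neq0),\qquad
|\pd^\gamma\varrho|\leq\lambda^{|\gamma|}\varrho,\qquad
|\pd^\gamma R|\leq c_0\,\e\,\lambda^{|\gamma|}\varrho .
\end{equation}
Its \emph{generalized energy} is $E(t):=\int_{\T^d}(|v|^2+d\e\varrho)\,dx$.
\end{defi}

\section{Strategy of the proof}\label{strat}

We first describe one step informally. Space-time is cut into parallel bands, which sweep through the fluid at high speed. Each band carries a shear wave with one of the $I$ polarizations $\xi_i$. The wave is switched on at the leading edge of the band, evolves freely, and is switched off at the trailing edge. Since it lives for a very short time, its evolution can be computed to any order. The new stress is therefore negligible outside thin \emph{fronts} at the edges of the bands.

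If the frequency grows by a factor $L$, the fronts fill a fraction of about $1/L$ of each time slice. So at frequency $\lambda$ the stress essentially lives on a set of measure about $1/\lambda$, which corresponds to the regularity $H^{1/2}$.

The negligible errors must be corrected too. A stress of size $\varrho$ calls for waves of amplitude $\varrho^{1/2}$, and these leave a stress of size up to $\varrho^{1/2}$ on the fronts. For this reason we control the integrals of $\varrho,\varrho^{1/2},\varrho^{1/4},\dots$ together.

Given $0<\theta<s<1/2$, we choose, in this order:
\begin{itemize}
\item an integer $m$ such that $\kappa:=\frac{m-1}{m+7}>2s$;
\item $\alpha>0$ such that $b:=1+(m+7)\alpha$ satisfies $2sb<\kappa$ and $2(b-1)\leq1-2\theta$;
\item an integer $n\geq1$ such that the numbers $\kappa_j:=\kappa(1-b^{j-n})$, $0\leq j\leq n$, satisfy $\kappa_0>2sb$;
\item $N:=2^{n+1}$, $M:=\lceil2N/\alpha\rceil+3$ and $\beta:=\alpha/4$;
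\item a large integer $\lambda_0$.
\end{itemize}
We then define
\[
\e_q:=\lceil\lambda_q^\alpha\rceil^{-1},\qquad\lambda_{q+1}:=\lambda_q\,\e_q^{-m-7}.
\]
Implicit constants may depend on $d,\theta,s$, the above exponents and the $\bar C_k$, but not on $q$ or $\lambda_0$. Note that $b<3/2$ and $\lambda_{q+1}\sim\lambda_q^b$. Note also that $b\kappa_j=\kappa_{j+1}+(m-1)\alpha$ and $1-\kappa_0>\frac8{m+7}>8\alpha$. Hence, for $\lambda_0$ large,
\begin{equation}\label{rel}
\e_q^m\lambda_q^{-\kappa_{j+1}}\lsim\e_q\lambda_{q+1}^{-\kappa_j},\qquad
\e_q^2\leq\e_{q+1},\qquad
\e_q^M\leq\e_q^3\lambda_{q+1}^{-N},\qquad
\lambda_{q+1}^{\kappa_0}\leq\e_q^8\lambda_{q+1}.
\end{equation}

\begin{defi}[Sparse subsolutions]
A \emph{sparse subsolution of level $q$} is a weighted subsolution $(v_q,R_q,\varrho_q)$ with frequency $\lambda_q$ and amplitude $\e_q$ such that $|v_q-\bar v|\leq1-2^{-q}$ and
\begin{equation}\label{sparse}
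\int_{\T^d}\varrho_q^{\,2^{-j}}(x,t)\,dx\leq\lambda_q^{-\kappa_j}\qquad\text{for all }t\in\R,\ 0\leq j\leq n.
\end{equation}
We denote its generalized energy by $E_q$.
\end{defi}

\section{Main iterative propositions}\label{props}

\begin{propo}[From one level to the next]\label{P1}
Let $\lambda_0$ be sufficiently large. There are numbers $0<b_q\lsim\e_{q+1}$, depending only on the parameters, with the following property. To every sparse subsolution of level $q$ one can associate one of level $q+1$ such that
\begin{gather}
|\pd^\gamma(v_{q+1}-v_q)|\lsim(\e_q\varrho_q)^{1/2}(\e_q\lambda_{q+1})^{|\gamma|}\qquad\text{for }|\gamma|\leq M,\label{incr}\\
E_{q+1}(t)=E_q(t)+b_q\qquad\text{for all }t.\label{en}
\end{gather}
If two subsolutions of level $q$ coincide for $t<t_*$, their successors coincide for $t<t_*-\e_q/\lambda_q$.
\end{propo}

This is proved in Section \ref{iter} by means of the next statement, in which the given fields vary on the unit scale.

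\begin{propo}[Main perturbation step]\label{P2}
Fix a sequence of constants $C_k$. Let $1/\e$ and $\mu$ be positive integers with $\mu\leq\e^{-1-1/\alpha}$, and set
\[
h:=\e^m,\qquad r:=\e^{m+5},\qquad\psi(X):=\e^{-3}t+\e^{-1}x_1 .
\]
On $(\R/\mu\Z)^d\times\R$, let $v$ be divergence-free, let $0<a\leq1$, and let $B$ be symmetric with $|B-\Id|\leq2c_0$. Let $\Lambda$ be of the form \eqref{Lam}. Assume that, for all $\gamma$ and $k$,
\[
|\pd^\gamma v|+a^{-1}|\pd^\gamma a|+|\pd^\gamma B|\leq C_{|\gamma|},\qquad
\|\nu_1\|_{C^k}+\|\nu_2\|_{C^k}\leq C_kr^2 .
\]
If $\e$ is sufficiently small, there are a smooth divergence-free field $u$, smooth symmetric traceless tensors $S,S'$ and a function $p$ such that
\begin{equation}\label{pert}
\pd_tu+\dv(v\otimes u+u\otimes v+u\otimes u)+\Lambda u+\nabla p=\dv(a^2B+S+S').
\end{equation}
The tensor $S$ is supported in the fronts $\{\dist(I\psi,\Z)\leq2h\}$, and for $|\gamma|\leq M$
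\begin{gather}
|\pd^\gamma u|\lsim ar^{-|\gamma|},\qquad|\pd^\gamma S|\lsim\e^2ar^{-|\gamma|},\qquad|\pd^\gamma S'|\lsim\e^M,\label{pest}\\
\Big\|\mu^{-d}\int\big(2v\cdot u+|u|^2-a^2\tr B\big)\,dx\Big\|_{C^M(\R)}\lsim\e^M.\label{pen}
\end{gather}
The implicit constants and the smallness of $\e$ depend only on $d,\theta,m,\alpha,M$ and the $C_k$. At time $t$, the fields $u,S,S'$ depend on $v,a,B$ only through their values and derivatives at time $t$.
\end{propo}

The proof occupies Sections \ref{prof} and \ref{pstep}.

\section{Proof of the existence theorems}\label{fin}

Set
\[
T_0:=(\e_0\lambda_0)^{-1},\qquad\ell_0:=\e_0\lambda_0^{-\kappa_0},\qquad e_0:=d\e_0\int_0^1P_{\ell_0}.
\]
By \eqref{bump} and $1-\kappa_0>8\alpha$,
\begin{equation}\label{slope}
T_0\to0\quad\text{and}\quad e_0/T_0\sim\lambda_0^{1-\kappa_0-3\alpha}\to\infty\qquad\text{as }\lambda_0\to\infty.
\end{equation}

\begin{lemma}[Convergence of the scheme]\label{conv}
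Let $0<\delta<1$, and let $\lambda_0$ be sufficiently large in terms of $\delta$ and the $\bar C_k$. Assume \eqref{data}, and let $\phi:\R\to[\frac12,1]$ satisfy $\|\phi\|_{C^k}\leq\bar C_k$ for all $k$. Then \eqref{gen} has a weak solution $v^\phi\in C^0(\R;H^s)$ with
\begin{gather}
\|v^\phi-\bar v\|_{C^\beta(\T^d\times\R)}+\sup_t\|v^\phi(t)-\bar v(t)\|_{H^s}<\delta,\label{close}\\
\|v^\phi(t)\|_{L^2}^2=\|\bar v(t)\|_{L^2}^2+e_0\,\phi(t/T_0)+\sum_{q\geq0}b_q.\label{profile}
\end{gather}
If $\phi=\tilde\phi$ on $(-\infty,\frac12]$, then $v^\phi(0)=v^{\tilde\phi}(0)$.
\end{lemma}
\begin{proof}
Let $v_0:=\bar v$, $R_0:=0$ and $\varrho_0:=\phi(t/T_0)P_{\ell_0}(x_1)$. Both $1/T_0$ and $1/\ell_0$ are at most $\e_0\lambda_0$, and $\int\varrho_0^{\,2^{-j}}dx\lsim\e_0\lambda_0^{-\kappa_0}$. So this is a sparse subsolution of level $0$, and we can iterate Proposition \ref{P1}. By \eqref{incr}, \eqref{sparse} and interpolation,
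\[
\|v_{q+1}-v_q\|_{C^\beta}\lsim\lambda_q^{b\beta-\alpha/2},\qquad
\sup_t\|v_{q+1}(t)-v_q(t)\|_{H^s}\lsim\lambda_q^{sb-\kappa_0/2}.
\]
Both exponents are negative, so the $v_q$ converge to a field $v^\phi$ satisfying \eqref{close}. It solves \eqref{gen}, since $R_q\to0$ uniformly. Passing to the limit in \eqref{en} gives \eqref{profile}. The last claim holds because $\sum_q\e_q/\lambda_q<T_0/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\nu_1=1$ and $\nu_2=0$. Let $\bar v$ be a smooth divergence-free field, compactly supported in time, which agrees on some interval $[0,T_*]$ with the smooth solution with datum $w$. On that interval \eqref{gen} reduces to \eqref{FNS}.

Choose functions $\phi_\tau:\R\to[\frac12,1]$, $\tau\in[0,1]$, bounded in every $C^k$ uniformly in $\tau$. We require that they coincide on $(-\infty,\frac12]$, are pairwise distinct on $[0,1]$, and satisfy $\phi_\tau'\leq-\frac18$ on $[0,1]$. Apply Lemma \ref{conv} with $\delta<1$, and set $T:=T_0$.

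The fields $v=v^{\phi_\tau}$ have a common datum $w_\delta$, and their kinetic energies are distinct functions on $[0,T]$. By \eqref{close} and \eqref{profile}, $\mathfrak E_v$ is $C^1$ and
\[
\mathfrak E_v'(t)\leq C(\bar v)-\frac{e_0}{16\,T_0}\qquad\text{on }[0,T].
\]
By \eqref{slope}, for $\lambda_0$ large we have $T\leq T_*$ and \eqref{anom}. After time $T$ we continue $v$ by a Leray solution with datum $v(T)$. The result satisfies \eqref{EI}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{long}]
With $\bar v=0$ and $\phi\equiv1$, Lemma \ref{conv} gives a solution $\tilde v$ of \eqref{gen} such that $\|\tilde v\|_{H^s}\leq1$ and $\|\tilde v\|_{L^2}^2\equiv e_*\in(0,1]$. The number $e_*$ depends on $\nu_1,\nu_2$ only through the $\bar C_k$. Let $\Omega(t)>0$ and $\tau(t):=\int_0^t\Omega$. Then
\[
v(x,t):=\Omega(t)\,\tilde v(x,\tau(t))
\]
solves \eqref{FNS} on $[0,T]$, provided that on this interval
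\begin{equation}\label{nus}
\nu_1(\tau(t))=1/\Omega(t),\qquad\nu_2(\tau(t))=\Omega'(t)/\Omega(t)^2.
\end{equation}

(a) Extend $e$ to a smooth positive function on $\R$ which is constant outside a compact set. Take $\Omega:=(e/e_*)^{1/2}$ and define $\nu_1,\nu_2$ by \eqref{nus} for all $t$. Their $k$-th derivatives are $e_*^{(k+1)/2}$ times bounded functions of $t$ determined by $e$. So \eqref{data} holds with constants $\bar C_k$ which can be fixed before $e_*$ is known. Finally, $\|v\|_{L^2}^2=\Omega^2e_*=e$.

(b) For $K\geq1$ take $\Omega(t):=2K\exp(K(T-t))$, so that $\Omega=\Omega(0)-K\tau$. Fix a smooth function $\zeta$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$, and set
\[
\nu_1(\tau):=\frac{\zeta(\tau-\tau(T))}{\Omega(0)-K\tau},\qquad\nu_2:=-K\nu_1 .
\]
Then \eqref{nus} holds. The denominator is at least $K$ on the support of $\nu_1$, so \eqref{data} holds with constants independent of $K$. This fixes $e_*$, and we choose $K:=2/e_*$. Then $\mathfrak E_v'\leq\Omega^2(1-Ke_*)\leq-1$ on $[0,T]$. We continue $v$ after time $T$ as before.
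\end{proof}

\section{Oscillatory profiles}\label{prof}

In this section and the next we are in the setting of Proposition \ref{P2}. Let $J$ be a large integer, to be fixed at the end. Constants may depend on $J$, but not on $\e$ or $\mu$.

A function $f(X)$ is \emph{negligible} if $\|f\|_{C^k}\lsim_k\e^{J-c(k)}$ for every $k$, where $c(k)$ does not depend on $J$. We write $f\equiv f'$ if $f-f'$ is negligible. Since $\mu\leq\e^{-1-1/\alpha}$, Sobolev embedding shows that $\Lambda$ and $\mathcal R$ preserve negligibility.

\begin{defi}[Classes of profiles]
A \emph{profile} is a smooth function $f(X,\sigma,y)$, with $\sigma\in[0,1]$ and $y\in\R/\Z$. We write $f\in\cL$ if, for all $k,\gamma,l$,
\[
\sup_{X,y}\int_0^1\big|(h\pd_\sigma)^k\pd_X^\gamma\pd_y^lf\big|\,d\sigma\lsim_{k,\gamma,l}1 .
\]
We write $f\in\cS$ if $f\in\cL$ and $\pd_\sigma f\in\cL$. Averages are denoted by $\langle\cdot\rangle_\sigma$ and $\langle\cdot\rangle_y$, and primitives with zero average by $\pd_\sigma^{-1}$ and $\pd_y^{-1}$.
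\end{defi}

The class $\cS$ allows jumps in $\sigma$ which are smoothed at scale $h$. If $f\in\cS$, all the functions $(h\pd_\sigma)^k\pd_X^\gamma\pd_y^lf$ are uniformly bounded, because $W^{1,1}(0,1)\subset L^\infty$. Setting
\[
\D:=\nabla_x+\e^{-1}e_1\pd_\sigma,
\]
we deduce the following rules:
\begin{equation}\label{rules}
\cS\cdot\cS\subset\cS\subset\cL,\qquad\cS\cdot\cL\subset\cL,\qquad h\cL\subset\cS,\qquad
\D\,\cS\subset\e^{-1}\cL,\qquad\int_0^\sigma\cL\subset\cS .
\end{equation}
By the last two rules, one derivative followed by one integration in $\sigma$ loses no power of $h$. Both classes are preserved by $\pd_X$, by $h\pd_\sigma$, and by Fourier multipliers in $y$ of polynomial growth. Since $a\leq1$ and $|\pd^\gamma a|\lsim a$, a factor $a$ can be carried through all these rules.

Fix $\chi\in C_c^\infty(\R;[0,1])$, supported in $[h,1-h]$ and equal to $1$ on $[2h,1-2h]$, with $|\chi^{(k)}|\lsim h^{-k}$. For $1\leq i\leq I$ set
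\[
\chi_i(\sigma):=\chi(I\sigma-i+1).
\]
These functions belong to $\cS$ and have disjoint supports in $(0,1)$. Given $g_i(X,\sigma)\in\cS$, define the phases
\[
\varphi_i:=\int_0^\sigma g_i,\qquad\Phi_i(X,\sigma):=r^{-1}\big(\eta_i\cdot x+\e^3\varphi_i\big).
\]

\begin{defi}[Types and realizations]
A profile has \emph{type $0$} if it is independent of $y$, extends to a smooth $1$-periodic function of $\sigma$, and has zero average in $\sigma$. It has \emph{type $i\geq1$} if it has zero average in $y$ and vanishes for $\sigma\notin\supp\chi_i$.

If $f$ vanishes for $\sigma\notin\supp\chi_i$, its \emph{realization} is
\[
[f](X):=f(X,\sigma,\Phi_i(X,\sigma)),\qquad\sigma=\psi(X)\bmod1 .
\]
Profiles which are periodic in $\sigma$ and independent of $y$ are realized by the same substitution for $\sigma$.
\end{defi}

Realizations are smooth, and they are periodic in $x$ because $1/\e$ and $1/r$ are integers. Put $\D^{(0)}:=\D$ and, for $i\geq1$,
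\begin{equation}\label{K}
\D^{(i)}:=\D+(\D\Phi_i)\pd_y=r^{-1}(\eta_i\pd_y+\mathsf K_i),\qquad\mathsf K_i:=r\D+\e^3(\D\varphi_i)\pd_y .
\end{equation}
The components of $\D^{(i)}$ commute, and $\nabla[f]=[\D^{(i)}f]$ for $f$ of type $i$. Since $\e^3\D\varphi_i=\e^2g_ie_1+\e^3\nabla_x\varphi_i$ and $r\e^{-1}\pd_\sigma=\e^4h\pd_\sigma$, we have
\[
\mathsf K_i\,\cS\subset\e\cS .
\]
Likewise, the time derivative of $[f]$ is the realization of
\begin{equation}\label{dt}
\big(\pd_t+\e^{-3}\pd_\sigma+r^{-1}(g_i+\e^3\pd_t\varphi_i)\pd_y\big)f,
\end{equation}
where the last term is absent if $f$ does not depend on $y$. Therefore
\begin{equation}\label{cost}
|\pd^\gamma[f]|\lsim r^{-|\gamma|}\ \text{ if }f\in\cS,\qquad|\pd^\gamma[f]|\lsim ar^{-|\gamma|}\ \text{ if }f\in a\cS .
\end{equation}
In particular, profiles in $\e^J\cS$ have negligible realizations.

\begin{lemma}[Operators on profiles]\label{ops}
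For $0\leq i\leq I$ there are linear operators $\G_i,\PP_i,\Lambda_i$ on profiles of type $i$, with $\PP_i$ acting on vector fields, such that the following holds for $f\in\cS$.
\begin{enumerate}
\item[(i)] $\Delta[\G_if]\equiv[f]$. If $i\geq1$, then $\D^{(i)}\G_if\in r\cS$.
\item[(ii)] $\PP_if\in\cS$ and $\D^{(i)}\cdot\PP_if=0$. The field $[\PP_if]$ has zero mean, and $[f]-[\PP_if]\equiv\nabla\pi$ for some $\pi$. If $i\geq1$, then $\PP_if-\Pi_if\in\e\cS$, where $\Pi_i$ is the orthogonal projection onto $\eta_i^\perp$.
\item[(iii)] $\Lambda_if\in\cS$ and $\Lambda[f]\equiv[\Lambda_if]$.
\end{enumerate}
The inclusions also hold with $a\cS$ in place of $\cS$. The operators are differential in $X$. For $i\geq1$ they are polynomials in $\mathsf K_i$ whose coefficients are Fourier multipliers in $y$, so they do not enlarge supports in $\sigma$.
\end{lemma}
\begin{proof}
Set
\[
\mathsf J_0:=\e^2\pd_\sigma^{-2},\qquad\mathsf J_i:=r^2|\eta_i|^{-2}\pd_y^{-2}\ \ (i\geq1),\qquad
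\mathsf T_i:=1-(\D^{(i)}\cdot\D^{(i)})\mathsf J_i .
\]
Then $\mathsf T_0=-2\e\pd_{x_1}\pd_\sigma^{-1}-\e^2\Delta_x\pd_\sigma^{-2}$. For $i\geq1$, by \eqref{K}, every term of $\mathsf T_i$ contains $\mathsf K_i$. In both cases $\mathsf T_i\cS\subset\e\cS$. We define
\[
\G_i:=\mathsf J_i\sum_{k=0}^{J-1}\mathsf T_i^k,\qquad
\PP_if:=(\D^{(i)}\cdot\D^{(i)})\G_if-\D^{(i)}(\D^{(i)}\cdot\G_if).
\]
We have $(\D^{(i)}\cdot\D^{(i)})\G_i=1-\mathsf T_i^J$. Moreover, each operator $\D^{(i)}_j\D^{(i)}_l\mathsf J_i$ preserves $\cS$. For $i\geq1$ it equals the number $(\eta_i)_j(\eta_i)_l/|\eta_i|^2$, up to terms containing $\mathsf K_i$. This proves (i) and (ii).

For (iii) and $\Xi\in\R^d\setminus\{0\}$, let $\mathsf t_\Xi(\zeta)$ be the Taylor polynomial of degree $J-1$ of $\zeta\mapsto|\Xi+\zeta|^{2\theta}$ at $0$. Treating the cases $|\zeta|\leq|\Xi|/2$ and $|\zeta|>|\Xi|/2$ separately, we find
\begin{equation}\label{tay}
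\big||\Xi+\zeta|^{2\theta}-\mathsf t_\Xi(\zeta)\big|\lsim|\Xi|^{2\theta-J}|\zeta|^J\qquad\text{for all }\zeta\in\R^d.
\end{equation}
Expand $f$ in a Fourier series, in $\sigma$ if $i=0$ and in $y$ if $i\geq1$. On the $k$-th mode, $k\neq0$, define
\[
\mathsf L_0:=\mathsf t_\Xi(-\mathrm i\nabla_x)\ \text{ with }\Xi=2\pi ke_1/\e,\qquad
\mathsf L_i:=\mathsf t_\Xi(-\mathrm i\mathsf K_i/r)\ \text{ with }\Xi=2\pi k\eta_i/r .
\]
These operators preserve real profiles. We set $\Lambda_i:=\nu_1\mathsf L_i+\nu_2$.

For $i\geq1$, homogeneity gives $\mathsf L_if\in r^{-2\theta}\cS$. For $i=0$, the Fourier coefficients of $f$ and their $X$-derivatives are $O(|k|^{-1}(1+h|k|)^{-l})$ for every $l$, and the coefficients of $\mathsf t_\Xi$ are $O(|k|/\e)$. Hence $\mathsf L_0f\in\e^{-1}h^{-1}\cL\subset r^{-2}\cS$. The bounds on $\nu_1,\nu_2$ now give $\Lambda_if\in\cS$ in both cases.

The realization of the $k$-th mode has the form $e^{\mathrm i\Xi\cdot x}F_k(X)$. The operators $(-\Delta)^\theta$ and $\mathsf L_i$ act on $F_k$ as $|\Xi-\mathrm i\nabla|^{2\theta}$ and $\mathsf t_\Xi(-\mathrm i\nabla)$ respectively. A spatial derivative of $F_k$ corresponds to $\nabla_x$ if $i=0$, and to $\mathsf K_i/r$ if $i\geq1$. In both cases $|\Xi|^{-J}\nabla^J$ gains a factor $\e^J$. We apply \eqref{tay}, Plancherel's theorem and Sobolev embedding. Any fixed number of further derivatives, the volume of the torus and the sum over $k$ cost a power of $1/\e$ independent of $J$. Thus $(-\Delta)^\theta[f]\equiv[\mathsf L_if]$.
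\end{proof}

\section{Perturbation step}\label{pstep}

We now prove Proposition \ref{P2}.

\step{Step 1: The ansatz}
The unknown is a tuple $\Theta=(A_i,g_i,Q_i,Z)_{1\leq i\leq I}$ of elements of $\cS$. The functions $A_i(X)$ and $g_i(X,\sigma)$ are scalar. The vector $Q_i(X,\sigma,y)$ has zero average in $y$, and the vector $Z$ has type $0$. We set
\begin{gather*}
U_0:=\e aZ,\qquad U_i:=a\chi_i\,\big(A_i\xi_i\cos2\pi y+\e Q_i\big)\quad(i\geq1),\\
W_i:=\PP_iU_i\quad(i\geq0),\qquad V:=v+W_0,\qquad u:=\sum_{i=0}^I[W_i].
\end{gather*}
By Lemma \ref{ops}, the fields $[W_i]$ and $[V]$ are divergence-free, and $u$ has zero mean. Since $\xi_i\perp\eta_i$,
\begin{equation}\label{lead}
W_0\in\e a\cS,\qquad W_i-a\chi_iA_i\xi_i\cos2\pi y\in\e a\cS\quad(i\geq1).
\end{equation}
The estimate on $u$ in \eqref{pest} then follows from \eqref{cost}.

Let $\omega:=\frac12\int_0^1\chi_i^2\sim1$, which does not depend on $i$, and define
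\begin{gather*}
F:=v\otimes W_0+W_0\otimes v+W_0\otimes W_0+\sum_{i\geq1}\langle W_i\otimes W_i\rangle_y,\\
B':=a^{-2}\langle F\rangle_\sigma-\omega\sum_{i\geq1}A_i^2\,\xi_i\otimes\xi_i .
\end{gather*}
Since $\langle W_0\rangle_\sigma=0$, \eqref{lead} gives $B'\in\e\cS$.

For $i\geq1$, the identity $\D^{(i)}\cdot W_i=0$ means that $W_i\cdot\D\Phi_i=-\pd_y^{-1}(\D\cdot W_i)$. Hence
\begin{equation}\label{self}
\D^{(i)}\cdot(W_i\otimes W_i)=H_i:=(W_i\cdot\D)W_i-\big(\pd_y^{-1}\D\cdot W_i\big)\pd_yW_i .
\end{equation}
The large factor $1/r$ has disappeared from this expression. With the notation $((\D V)^Tf)_j:=\sum_l(\D_jV_l)f_l$, we set
\begin{align*}
N_0&:=\pd_tU_0+\D\cdot(F-\langle F\rangle_\sigma)+\Lambda_0U_0,\\
N_i&:=\pd_tU_i+(V\cdot\D)U_i+(\D V)^T(U_i-W_i)+(W_i\cdot\D)V+H_i-\langle H_i\rangle_y+\Lambda_iU_i .
\end{align*}
Each $N_i$ has type $i$. Every product above contains $\D$ at most once, and has a factor in $a\cS$ or a derivative of such a factor. So \eqref{rules} gives
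\begin{equation}\label{N}
N_i\in\e^{-1}a\cL\qquad(0\leq i\leq I).
\end{equation}

\step{Step 2: The profile equations}
We consider the system
\begin{align}
A_i&=\big(L_i(B-B')/\omega\big)^{1/2},\label{s1}\\
g_i&=-V\cdot\eta_i-\e^3(\pd_t\varphi_i+V\cdot\D\varphi_i),\label{s2}\\
Q_i&=-\e^2a^{-1}\int_0^\sigma N_i,\label{s3}\\
Z&=-\e^2a^{-1}\pd_\sigma^{-1}N_0,\label{s4}
\end{align}
which we write as $\Theta=\mathcal F(\Theta)$. Let
\[
\Theta^0:=\big((L_i(B)/\omega)^{1/2},\,-v\cdot\eta_i,\,0,\,0\big)\in\cS.
\]
We claim that, for $\Theta,\tilde\Theta\in\cS$ and $\e$ small,
\begin{equation}\label{contr}
\mathcal F(\Theta)-\Theta^0\in\e\cS,\qquad
\Theta-\tilde\Theta\in\e^k\cS\ \Longrightarrow\ \mathcal F(\Theta)-\mathcal F(\tilde\Theta)\in\e^{k+1}\cS .
\end{equation}

Consider the first inclusion. For \eqref{s1} it follows from $B'\in\e\cS$, since $|B-B'-\Id|\leq3c_0$ and the square roots are smooth on this ball by Lemma \ref{geo}. For \eqref{s2} it follows from $W_0\in\e\cS$ and $\e^3\D\varphi_i\in\e^2\cS$. For \eqref{s3} and \eqref{s4} it follows from \eqref{N} and the last rule in \eqref{rules}.

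For the implication, recall that $\mathsf K_i$ is affine in $g_i$. Hence $B'$, and the differences between the right-hand sides of \eqref{s2}--\eqref{s4} and the entries of $\Theta^0$, are finite sums of multilinear expressions in $\Theta$. The estimates above apply to each of these expressions, with each argument ranging over $\cS$, and place it in $\e\cS$. Taking differences one argument at a time proves the implication for them. For \eqref{s1} we then use the fundamental theorem of calculus.

Let $\Theta^{k+1}:=\mathcal F(\Theta^k)$. By \eqref{contr} and induction, $\Theta^k\in\cS$ and $\Theta^{k+1}-\Theta^k\in\e^{k+1}\cS$ for $k\leq J$. The loss of derivatives in $\mathcal F$ is harmless, because $\cS$ controls derivatives of every order and we iterate only finitely many times.

From now on $\Theta:=\Theta^J$, so that \eqref{s1}--\eqref{s4} hold up to errors in $\e^J\cS$. In particular, \eqref{s1} and Lemma \ref{geo} yield
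\begin{equation}\label{mean}
\langle F\rangle_\sigma\equiv a^2B .
\end{equation}

\step{Step 3: The equations satisfied by the realizations}
Write $w_i:=[W_i]$, and $f\cong f'$ if $f-f'$ is the sum of a gradient and a negligible field. By \eqref{s4}, $[\e^{-3}\pd_\sigma U_0+N_0]\equiv0$. By \eqref{dt} and Lemma \ref{ops}, this gives
\begin{equation}\label{slow}
\pd_tw_0+\dv\big([F]-\langle F\rangle_\sigma\big)+\Lambda w_0\cong0 .
\end{equation}

Now let $i\geq1$. By \eqref{s3}, $[\e^{-3}\pd_\sigma U_i+N_i]\equiv[Y_i]$, where
\[
Y_i:=\e^{-3}a\chi_i'\,\big(A_i\xi_i\cos2\pi y+\e Q_i\big)+(1-\chi_i)N_i .
\]
This profile has type $i$ and belongs to $\e^{-3}h^{-1}a\cS$. Since $N_i$ vanishes outside $\supp\chi_i$, $Y_i$ is supported in $\{\dist(I\sigma,\Z)\leq2h\}$.

By \eqref{K} and \eqref{dt}, the derivative $\pd_t+[V]\cdot\nabla$ corresponds to the operator
\[
\e^{-3}\pd_\sigma+\pd_t+V\cdot\D+r^{-1}\big(g_i+V\cdot\eta_i+\e^3(\pd_t\varphi_i+V\cdot\D\varphi_i)\big)\pd_y .
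\]
The contribution of the last term is negligible by \eqref{s2}. Moreover, \eqref{self} shows that $[H_i-\langle H_i\rangle_y]=\dv O_i$, where
\[
O_i:=w_i\otimes w_i-[\langle W_i\otimes W_i\rangle_y].
\]
We obtain
\[
(\pd_t+[V]\cdot\nabla+\Lambda)[U_i]+(\nabla[V])^T([U_i]-w_i)+(w_i\cdot\nabla)[V]+\dv O_i\equiv[Y_i].
\]
By Lemma \ref{ops}, $[U_i]\equiv w_i+\nabla\pi_i$. The terms containing $\pi_i$ add up to the gradient of $(\pd_t+[V]\cdot\nabla+\Lambda)\pi_i$. Therefore
\begin{equation}\label{fast}
\pd_tw_i+\dv\big([V]\otimes w_i+w_i\otimes[V]+O_i\big)+\Lambda w_i\cong[Y_i].
\end{equation}

\step{Step 4: The new stress}
We define
\[
S:=\sum_{i\geq1}\big(\nabla[\G_iY_i]+(\nabla[\G_iY_i])^T\big)^\circ .
\]
By Lemma \ref{ops}, $\dv S\cong\sum_i[Y_i]$, and $S$ is supported in the fronts. It is a sum of realizations of profiles in $r\e^{-3}h^{-1}a\cS=\e^2a\cS$. So \eqref{cost} gives the estimate on $S$ in \eqref{pest}.

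The fields $w_1,\dots,w_I$ have disjoint supports, and hence
\begin{equation}\label{quad}
v\otimes u+u\otimes v+u\otimes u=[F]+\sum_{i\geq1}\big([V]\otimes w_i+w_i\otimes[V]+O_i\big).
\end{equation}
Adding \eqref{slow} and the equations \eqref{fast}, and using \eqref{mean}, we get
\[
\pd_tu+\dv(v\otimes u+u\otimes v+u\otimes u)+\Lambda u+\nabla p=\dv(a^2B+S)+f
\]
with $f$ negligible. All the other terms have zero spatial mean, so $f$ does too. Thus \eqref{pert} holds, with a new $p$, for the negligible tensor $S':=\mathcal Rf$.

\step{Step 5: The energy}
Take the trace of \eqref{quad} and use \eqref{mean}. Up to a negligible function, $2v\cdot u+|u|^2-a^2\tr B$ equals
\[
\big[\tr(F-\langle F\rangle_\sigma)\big]+\sum_{i\geq1}\big[2V\cdot W_i+|W_i|^2-\langle|W_i|^2\rangle_y\big].
\]
These profiles belong to $\cS$ and have types $0,1,\dots,I$. By Lemma \ref{ops}(i), their realizations are Laplacians up to negligible terms. So their spatial averages are negligible.

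We now fix $J$ so large that \eqref{pen} and the estimate on $S'$ hold. The construction involves no integration in $t$, which gives the last assertion of Proposition \ref{P2}.\qed

\section{From one level to the next}\label{iter}

We prove Proposition \ref{P1}. We write $\e=\e_q$, $\varrho=\varrho_q$, $\lambda'=\lambda_{q+1}$ and $\mu=\lambda_q/\e$, and we take $h,r,\psi$ as in Proposition \ref{P2}. Note that $\mu/r=\e\lambda'$. Constants are absorbed by positive powers of $\e$, by taking $\lambda_0$ large.

\step{Step 1: Mollification and perturbation}
Apply Lemma \ref{moll} to $v_q$ with a constant weight, and to $\varrho$ and $R_q/(c_0\e)$ with the weight $\varrho$. Set
\[
v:=v_q^\sharp,\qquad a:=(\e\varrho^\sharp)^{1/2},\qquad B:=\Id-a^{-2}R_q^\sharp .
\]
Since $|\varrho^\sharp-\varrho|\lsim\e^M\varrho$, we have $a^2\sim\e\varrho$. Likewise $|B-\Id|\leq2c_0$, and $\tr B=d$.

In the variables $\mu X$, these fields satisfy the assumptions of Proposition \ref{P2} with constants independent of $q$. The rescaling multiplies $\nu_1$ by $\mu^{2\theta-1}$ and $\nu_2$ by $\mu^{-1}$, and
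\[
\mu^{-1}\leq\mu^{2\theta-1}\leq\lambda_q^{-2(b-1)}\leq r^2.
\]
So the proposition applies. We denote by $u,S,S'$ the resulting fields in the original variables, and define
\[
v_{q+1}:=v_q+u,\qquad R_{q+1}:=S+S'',
\]
where
\[
S'':=S'+R_q-R_q^\sharp+\big((v_q-v)\otimes u+u\otimes(v_q-v)\big)^\circ .
\]
Since $a^2B+R_q^\sharp=a^2\Id$, equation \eqref{pert} shows that $\cE(v_{q+1})-\cE(\bar v)-\dv R_{q+1}$ is a gradient. Estimate \eqref{incr} follows from \eqref{pest}. It implies the first bound of \eqref{ind} at level $q+1$, as well as $|v_{q+1}-\bar v|\leq1-2^{-q-1}$.

The error in the energy is
\begin{align*}
\mathfrak e(t)&:=\int\big(|v_{q+1}|^2-|v_q|^2-d\e\varrho\big)\,dx\\
&\phantom{:}=\int\big(2v\cdot u+|u|^2-da^2\big)\,dx+\int\big(2(v_q-v)\cdot u+d\e(\varrho^\sharp-\varrho)\big)\,dx .
\end{align*}
By Lemma \ref{moll}, \eqref{pest}, \eqref{pen} and \eqref{rel}, for $|\gamma|\leq M$,
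\begin{equation}\label{tiny}
|\pd^\gamma S''|+|\pd^\gamma\mathfrak e|\lsim\e^M(\e\lambda')^{|\gamma|}\leq\e\,\e_{q+1}\lambda'^{-N}(\e\lambda')^{|\gamma|}.
\end{equation}

\step{Step 2: The new weight}
Let $\ell:=\e^{1/2}\lambda'^{-\kappa_0}$ and $G(X):=P_h(I\psi(\mu X))$. We set
\[
\tilde\varrho:=\tfrac14\varrho^{1/2}G+\lambda'^{-N},\qquad\varrho_{q+1}:=\tilde\varrho+z(t)P_\ell(x_1).
\]
The weight $\tilde\varrho$ will dominate the stress. The other term serves to adjust the energy: with
\[
z(t):=\frac13-\Big(\int_0^1P_\ell\Big)^{-1}\Big(\int\tilde\varrho\,dx+\frac{\mathfrak e(t)}{d\e_{q+1}}\Big),\qquad
b_q:=\frac d3\,\e_{q+1}\int_0^1P_\ell,
\]
the identity \eqref{en} holds.

By \eqref{bump}, each derivative of $G$ costs a factor $\mu\e^{-3}h^{-1}\leq\e\lambda'$. Each derivative of $P_\ell$ costs $1/\ell$, which is at most $\e\lambda'$ by \eqref{rel}. Together with \eqref{ind}, this gives for $|\gamma|\leq M$
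\begin{equation}\label{der}
|\pd^\gamma\tilde\varrho|\lsim(\e\lambda')^{|\gamma|}\tilde\varrho,\qquad|\pd^\gamma P_\ell|\lsim(\e\lambda')^{|\gamma|}P_\ell .
\end{equation}

Let $p=2^{-j}$ with $0\leq j<n$. At each time, $G$ is a function of $x_1$ with period $\e/(I\mu)$. Over one period $\varrho$ varies by a bounded factor. Therefore \eqref{bump}, \eqref{sparse} and \eqref{rel} give
\begin{equation}\label{gain}
\int\tilde\varrho^{\,p}\,dx\lsim h\int\varrho^{p/2}\,dx+\lambda'^{-Np}
\leq\e^m\lambda_q^{-\kappa_{j+1}}+\lambda'^{-2}\lsim\e\lambda'^{-\kappa_j}.
\end{equation}
Combining \eqref{tiny}, \eqref{der} and the case $j=0$ of \eqref{gain} with $\int_0^1P_\ell\sim\ell$, we find
\[
\big|\pd_t^k\big(z-\tfrac13\big)\big|\lsim\e^{1/2}(\e\lambda')^k\qquad\text{for }k\leq M.
\]
In particular $\frac14\leq z\leq\frac12$, so that $\tilde\varrho\leq\varrho_{q+1}\leq1$. With \eqref{der}, we also obtain the second bound of \eqref{ind} at level $q+1$.

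\step{Step 3: Sparseness and the stress}
For $0\leq j<n$, \eqref{gain} and \eqref{bump} give
\[
\int\varrho_{q+1}^{\,2^{-j}}\,dx\lsim\e\lambda'^{-\kappa_j}+\ell\lsim\e^{1/2}\lambda'^{-\kappa_j}.
\]
This proves \eqref{sparse} at level $q+1$, the case $j=n$ being trivial since $\kappa_n=0$.

By \eqref{bump}, $G\gtrsim1$ on the support of $S$. Hence \eqref{pest} and \eqref{rel} give
\[
|\pd^\gamma S|\lsim\e^{5/2}\varrho^{1/2}G\,\lambda'^{|\gamma|}\lsim\e^{1/2}\e_{q+1}\varrho_{q+1}\lambda'^{|\gamma|}\qquad\text{for }|\gamma|\leq M.
\]
By \eqref{tiny}, $S''$ obeys the same bound. This yields the third bound of \eqref{ind} at level $q+1$.

Finally, the only operation which is not local in time is the mollification at scale $1/\mu=\e_q/\lambda_q$. This proves the last assertion of Proposition \ref{P1}.\qed

\appendix
\section{Proof of Proposition \ref{rigid}}\label{app}

Let $v_\ell$ be a standard spatial mollification of $v$. For $t\in[0,T]$, the mollified equation gives
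\[
\mathfrak E_{v_\ell}(t)-\mathfrak E_{v_\ell}(0)=\int_0^t\!\!\int_{\T^d}\big((v\otimes v)_\ell-v_\ell\otimes v_\ell\big):\nabla v_\ell\,dx\,d\tau .
\]
Let $\omega_p(\ell,\tau):=\sup_{|z|\leq\ell}\|v(\cdot+z,\tau)-v(\cdot,\tau)\|_{L^p}$. By the commutator identity of \cite{CET}, the inner integral is bounded by $C\ell^{-1}\omega_\infty\omega_2^2$.

If $\theta\geq1/2$, then $\ell^{-1}\omega_2^2$ is bounded by $C\|v(\tau)\|_{H^{1/2}}^2$ and tends to $0$ for a.e.\ $\tau$, while $\omega_\infty$ is bounded. In the other case the integral is at most $C\ell^{\beta+2\theta-1}\|v(\tau)\|_{H^\theta}^2$. In both cases we conclude by dominated convergence as $\ell\to0$.\qed

\begin{thebibliography}{99}
\small
\bibitem{ABC} D. Albritton, E. Bru\'e, M. Colombo, Non-uniqueness of Leray solutions of the forced Navier-Stokes equations, \emph{Ann. of Math.} 196 (2022).
\bibitem{BCV} T. Buckmaster, M. Colombo, V. Vicol, Wild solutions of the Navier-Stokes equations whose singular sets in time have Hausdorff dimension strictly less than 1, \emph{J. Eur. Math. Soc.} 24 (2022).
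\bibitem{BDSV} T. Buckmaster, C. De Lellis, L. Sz\'ekelyhidi Jr., V. Vicol, Onsager's conjecture for admissible weak solutions, \emph{Comm. Pure Appl. Math.} 72 (2019).
\bibitem{BMNV} T. Buckmaster, N. Masmoudi, M. Novack, V. Vicol, \emph{Intermittent convex integration for the 3D Euler equations}, Ann. of Math. Studies 217 (2023).
\bibitem{BV} T. Buckmaster, V. Vicol, Nonuniqueness of weak solutions to the Navier-Stokes equation, \emph{Ann. of Math.} 189 (2019).
\bibitem{CCFS} A. Cheskidov, P. Constantin, S. Friedlander, R. Shvydkoy, Energy conservation and Onsager's conjecture for the Euler equations, \emph{Nonlinearity} 21 (2008).
\bibitem{CL} A. Cheskidov, X. Luo, Sharp nonuniqueness for the Navier-Stokes equations, \emph{Invent. Math.} 229 (2022).
\bibitem{CGM} C. Cheverry, O. Gu\`es, G. M\'etivier, Large-amplitude high-frequency waves for quasilinear hyperbolic systems, \emph{Adv. Differential Equations} 9 (2004).
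\bibitem{CDD} M. Colombo, C. De Lellis, L. De Rosa, Ill-posedness of Leray solutions for the hypodissipative Navier-Stokes equations, \emph{Comm. Math. Phys.} 362 (2018).
\bibitem{CET} P. Constantin, W. E, E. S. Titi, Onsager's conjecture on the energy conservation for solutions of Euler's equation, \emph{Comm. Math. Phys.} 165 (1994).
\bibitem{DRS} S. Daneri, E. Runa, L. Sz\'ekelyhidi Jr., Non-uniqueness for the Euler equations up to Onsager's critical exponent, \emph{Ann. PDE} 7 (2021).
\bibitem{DS} S. Daneri, L. Sz\'ekelyhidi Jr., Non-uniqueness and h-principle for H\"older-continuous weak solutions of the Euler equations, \emph{Arch. Ration. Mech. Anal.} 224 (2017).
\bibitem{DLS} C. De Lellis, L. Sz\'ekelyhidi Jr., The Euler equations as a differential inclusion, \emph{Ann. of Math.} 170 (2009).
\bibitem{DR} L. De Rosa, Infinitely many Leray-Hopf solutions for the fractional Navier-Stokes equations, \emph{Comm. Partial Differential Equations} 44 (2019).
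\bibitem{GKN} V. Giri, H. Kwon, M. Novack, A wavelet-inspired $L^3$-based convex integration framework for the Euler equations, \emph{Ann. PDE} 10 (2024).
\bibitem{GR} V. Giri, R.-O. Radu, The Onsager conjecture in 2D: a Newton-Nash iteration, \emph{Invent. Math.} 238 (2024).
\bibitem{G} M. Gorini, $L^2$-density of wild initial data for the hypodissipative Navier-Stokes equations, arXiv:2111.11173.
\bibitem{HQSZ} T. Y. Hou, X. Qin, P. Song, W. Zhang, A viscous cascade construction of nonunique Leray-Hopf solutions to the unforced 3D Navier-Stokes equations, arXiv:2611.06117.
\bibitem{HWY} T. Y. Hou, Y. Wang, C. Yang, Nonuniqueness of Leray-Hopf solutions to the unforced incompressible 3D Navier-Stokes equation, preprint (2025).
\bibitem{I} P. Isett, A proof of Onsager's conjecture, \emph{Ann. of Math.} 188 (2018).
\bibitem{K} A. K\"all\'en, Isometric embedding of a smooth compact manifold with a metric of low regularity, \emph{Ark. Mat.} 16 (1978).
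\bibitem{L} J. Leray, Sur le mouvement d'un liquide visqueux emplissant l'espace, \emph{Acta Math.} 63 (1934).
\bibitem{NV} M. Novack, V. Vicol, An intermittent Onsager theorem, \emph{Invent. Math.} 233 (2023).
\bibitem{O} V. I. Oseledets, On a new way of writing the Navier-Stokes equation. The Hamiltonian formalism, \emph{Russian Math. Surveys} 44 (1989).
\bibitem{RZZ} A. R\"uland, C. Zillinger, B. Zwicknagl, Higher Sobolev regularity of convex integration solutions in elasticity: the Dirichlet problem with affine data in $\mathrm{int}(K^{lc})$, \emph{SIAM J. Math. Anal.} 50 (2018).
\end{thebibliography}

\end{document}
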